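\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}[1]{\lfloor #1\rceil}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}

\title{A Subcubic Exponent for $n$-fold ILPs via Lifted Prices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $n$-fold integer linear program consists of $n$ blocks, each with $t$ variables and $s$ local equations, which are coupled by $r$ linking equations. Let $\Delta$ bound the entries of the matrix. Jansen, Lassota and Rohwedder solved such programs in time near-linear in $nt$, with the parameter dependence $(rs\Delta)^{O(r^2s+s^2)}$. Later algorithms improved the other factors, but kept the term $r^2s$. We give a deterministic algorithm with running time
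$(rs\Delta)^{O(rs\sqrt{r+s}+s^2)}L^2\cdot nt\log^3(nt)$,
where $L$ is the largest encoding length of an input number. In terms of the total block height $r+s$, the degree of the exponent drops from $3$ to $5/2$. As a special case, ILPs with $r$ equations and arbitrary variable bounds can be solved with parameter dependence $(r\Delta)^{O(r^{3/2})}$. The algorithm uses a few additional integer coordinates and linear prices on them to compute a short list of points, one of which is close to an optimal improving direction.
\end{abstract}

\section{Introduction}
We consider the integer linear program
$\max\{c^Tx\mid \mathcal Ax=b,\ \ell\le x\le u,\ x\in\Z^{nt}\}$ with
\[
\mathcal A=\begin{pmatrix}A_1&A_2&\cdots&A_n\\ B_1&&&\\ &B_2&&\\ &&\ddots&\\ &&&B_n\end{pmatrix},
\qquad A_i\in\Z^{r\times t},\quad B_i\in\Z^{s\times t}.
\]
This is an \emph{$n$-fold ILP}. The $t$ variables belonging to $A_i$ and $B_i$ form the $i$-th \emph{brick}. All entries of $\mathcal A$ are at most $\Delta$ in absolute value, and bounds may be infinite. We assume $r,s\ge1$ and $\Delta,nt\ge2$, and we count arithmetic operations.

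Jansen, Lassota and Rohwedder~\cite{JLR} solve $n$-fold ILPs in time $(rs\Delta)^{O(r^2s+s^2)}L^2\cdot nt\log^{O(1)}(nt)$. The term $r^2s$ has a simple origin. An improving direction may need norm $(rs\Delta)^{O(rs)}$, and a dynamic program tracks its partial sums in all $r$ linking rows. To our knowledge, every algorithm for general $n$-fold ILPs has so far paid for a table of this size. We show that this can be avoided.

\paragraph*{Summary of Results}
\begin{itemize}
\item We solve $n$-fold ILPs deterministically in time
\[
(rs\Delta)^{O(rs\sqrt{r+s}+s^2)}L^2\cdot nt\log^3(nt)
\]
(Theorem~\ref{thm:main}). The exponent is always $O(r^2s+s^2)$, and it is of smaller order whenever $r\to\infty$ and $s=o(r^2)$. For $s\le r$ it is $O(r^{3/2}s)$.
\item For ILPs with $r$ equations and bounded variables we obtain $(r\Delta)^{O(r^{3/2})}$ (Corollary~\ref{cor:few}) in place of $(r\Delta)^{O(r^2)}$~\cite{EW}. This gives a positive answer to the question of Rohwedder and W\k{e}grzycki~\cite{RW} whether $2^{O(r^{2-\eps})}$ is possible for $0/1$ matrices.
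\end{itemize}
The bound one would most like is $(rs\Delta)^{O(rs)}$, since the Exponential Time Hypothesis excludes $2^{o(rs)}$~\cite{HKKLL}. We neither reach nor refute it. The remark at the end of Section~\ref{sec:dir} explains the remaining factor $\sqrt{r+s}$.

\paragraph*{Outline of New Techniques}
Finding an improving direction reduces to a binary $n$-fold program with $(rs\Delta)^{O(rs)}$ variables. We approach its optimum $x$ in at most $\lceil\sqrt r\rceil$ rounds. In each round we extend the linking rows by coordinates of the form $\rd{\theta v}$, which detect long arithmetic relations among the moves $v$ still in play. We then prove that some price vector on the extended rows makes $x$ almost optimal, apart from few exceptions. Moreover, the moves that are cheap at this price generate only a small fraction of the previous sums. The next round keeps only the cheap moves.

The price is unknown, but it is approximately determined by one target vector. A packing argument shows that the guesses of all rounds together cost little more than one such target. The local constraints need extra care, because moves in a brick share variables and can be recombined. We therefore describe each brick by a list of short patterns and a set of variables on which every move is cheap. At the end, a dynamic program of small radius finds $x$.

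\paragraph*{Related Work}
De Loera et al.~\cite{DHOW} introduced $n$-fold ILPs, and Hemmecke, Onn and Romanchuk~\cite{HOR} gave the first FPT algorithm. Eisenbrand, Hunkenschr\"oder and Klein~\cite{EHK} obtained the exponent $O(r^2s+rs^2)$, which~\cite{JLR} lowered to $O(r^2s+s^2)$. The algorithms of~\cite{EHKKLO,HKLV} save logarithmic factors and handle separable convex objectives. Cslovjecsek et al.~\cite{CEHRW} need $2^{O(rs^2)}(rs\Delta)^{O(r^2s+s^2)}(nt)^{1+o(1)}$ operations. Their bound is strongly polynomial, and ours is not. If each $B_i$ is a row of ones and there are no upper bounds, the dependence $(nr\Delta)^{O(r)}$ is known; see~\cite{JOS} and the references there.

The closest work in method is that of Chen, Mao and Zhang~\cite{CMZ1,CMZ2}. For bounded ILPs without local constraints, they reach the dependence $\Delta^{2r+\eps}$ for every \emph{fixed} $r$. For fixed $r$ this is better than Corollary~\ref{cor:few}, but their theorem leaves the dependence on $r$ unspecified. We owe three ideas to these papers: adding hidden integer coordinates, repairing errors with a reserve of cheap items, and grouping targets by Macbeath regions. Jin and Mao~\cite{JM} independently used Macbeath regions for Subset Sum. Our contributions are the treatment of local constraints and a price lemma that makes much progress in a single round. It uses dissociated sets, a standard tool of additive combinatorics, in place of an inverse theorem. The outer augmentation loop is the one of~\cite{HOR,EHK,JLR}.

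\paragraph*{Structure of the Document}
Section~\ref{sec:pre} fixes notation and tools. Section~\ref{sec:dir} solves the binary program, using three structural lemmas. Section~\ref{sec:aug} derives the algorithm for $n$-fold ILPs. The structural lemmas are proved in Section~\ref{sec:str}.

\section{Preliminaries}\label{sec:pre}
We write $|w|$ for the $\ell_1$-norm, omit transposes in inner products, and let $\rd{\cdot}$ denote the nearest integer. We write $g\sqsubseteq w$ if $g_ew_e\ge0$ and $|g_e|\le|w_e|$ for all $e$. The \emph{Graver elements} of a matrix are the $\sqsubseteq$-minimal nonzero integer vectors in its kernel. For a finite set $V$ and an integer $\lambda$, the set $\lambda V$ consists of all sums of $\lambda$ elements of $V$.

\begin{theorem}[\cite{EHK}]\label{thm:graver}
A multiset of integer vectors in $[-\Delta,\Delta]^h$ with sum zero splits into zero-sum parts of size at most $(2h\Delta+1)^h$. The Graver elements of an $n$-fold matrix have $\ell_1$-norm $(rs\Delta)^{O(rs)}$.
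\end{theorem}

\begin{theorem}[Steinitz lemma~\cite{GS}]\label{thm:steinitz}
Vectors of norm at most $1$ in an $h$-dimensional normed space that sum to zero can be ordered so that all prefix sums have norm at most $h$.
\end{theorem}

\begin{theorem}[\cite{Ban}]\label{thm:transfer}
If a lattice of rank $h\ge1$ has Euclidean covering radius $\mu$ in its span, then its dual lattice has a nonzero vector of length at most $h/\mu$.
\end{theorem}

\paragraph*{Parameters}
Let $Q=(rs\Delta)^s$ and $G=(4s\Delta+1)^{2s}$. For a large absolute constant $C$ put
\[
\kappa=Q^C,\qquad k=\lceil r/\sqrt{r+s}\,\rceil,\qquad I=\kappa^{2\lceil r/k\rceil},\qquad \tau=2^k\kappa I .
\]
Note that $k\le r$ and $I^k\ge\kappa^{2r}$. We write $f\lesssim g$ if $f\le Q^{O(1)}g$ with an absolute constant \emph{that does not depend on $C$}. Only finitely many such estimates occur. We choose $C$ last, so that $\kappa$ exceeds all their factors.

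A sequence $S$ of vectors is \emph{dissociated} if its subset sums are distinct. Let $\spn S$ be the set of its combinations with coefficients in $\{0,\pm1\}$. A vector can be appended to $S$ without losing this property exactly if it is outside $\spn S$. For integer vectors in $[-2G^3\Delta,2G^3\Delta]^r$, counting subset sums shows that $S$ has length at most some $d\lesssim1$.

\begin{definition}
A \emph{core} is a program $\min\{cz\mid Az=0,\ z\in X\}$ with $A=(A_1\,A_2\cdots)$ and $X=\prod_iX_i$, where $X_i$ is the set of binary solutions of $B_iz_i=0$. The matrices have $r$ and $s$ rows and entries bounded by $\Delta$. The total number of variables is at most $\nu=Q^{O(r)}$.
\end{definition}

A \emph{local vector} is an integer vector $w$ supported in one brick $i$ with $B_iw=0$. Its \emph{type} is $Aw$. A \emph{step} is a nonzero local vector with $|w|\le G$. By Theorem~\ref{thm:graver}, every local vector $w$ has a \emph{decomposition} as a sum of steps $g\sqsubseteq w$. We call $w$ \emph{available} at $z\in X$ if $z+w\in X$. The steps in a decomposition of $z'-z$, for $z,z'\in X$, have disjoint supports and are available at $z$.

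\begin{definition}
A \emph{character} is a vector $\theta\in[0,1]^r\cap\kappa^{-2}\Z^r$. It is \emph{small} on $v\in\Z^r$ if $|\theta v-\rd{\theta v}|\le1/\kappa$. Given a list $\Theta=(\theta_1,\theta_2,\dots)$ of at most $k$ characters, the \emph{lift} of $v$ is
\[
\hat v=(v,\rd{\theta_1v},\rd{\theta_2v},\dots)\in\Z^D,\qquad D=r+|\Theta|\le2r .
\]
For a local vector $w$ we write $\hat w$ for the lift of its type.
\end{definition}

Lifting is additive on sums of fewer than $\kappa/2$ vectors on which the characters are small. We use this without further mention. The next lemma extends it to long vectors.

\begin{lemma}\label{lem:path}
Let $w_1+w_2+w_3=0$ be local vectors of one brick, and let $\theta$ be small on the type of every step $g\sqsubseteq w_l$, $l=1,2,3$. Then $\pi(w_l)=\sum_g\rd{\theta Ag}$ is the same for all decompositions of $w_l$, and $\pi(w_1)+\pi(w_2)+\pi(w_3)=0$.
\end{lemma}
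\begin{proof}
Take two decompositions of $w_l$ and a step $g$ of the first. At most $G$ steps of the second have a sum $w\sqsupseteq g$. Replace them by $g$ and a decomposition of $w-g$. This involves $\lesssim1$ steps, so the value is unchanged. Now use induction on $w_l-g$.

For the second claim, split $(w_1,w_2,w_3)$ without cancellation into elementary triples, which have $+1$ in one vector and $-1$ in another, at the same coordinate. Map each triple $(e_1,e_2,e_3)$ to $(B_ie_1,B_ie_2)\in[-\Delta,\Delta]^{2s}$ and apply Theorem~\ref{thm:graver}. Each part gives three vectors that are steps or zero and that sum to zero. Hence their rounded values sum to zero.
\end{proof}

\section{Computing Improving Directions}\label{sec:dir}
This section proves the following result, which replaces the dynamic program of earlier algorithms.

\begin{theorem}\label{thm:core}
A core can be solved deterministically in time $Q^{O(r\sqrt{r+s}+s)}$.
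\end{theorem}

With $\nu^{O(1)}$ operations, the algorithm of Frank and Tardos~\cite{FT} replaces $c$ by an integer vector with $\nu^{O(1)}$ bits that orders the binary points in the same way. We break ties by passing from $c_e$ to $2^\nu c_e+2^{e-1}$. The core now has a unique optimum, which we call $x$.

\paragraph*{Structural Ingredients}
A \emph{type set} is a set $V=-V$ of integer vectors in $[-G\Delta,G\Delta]^r$ that contains $0$. A list $\Theta$ \emph{fits} $V$ if each $\theta_l$ is small on $V$ and there is a real vector $\theta_l^\circ$ with
\begin{equation}\label{eq:fit}
|\theta^\circ_lv-\rd{\theta_lv}|\le 2^{l-1}/\tau\le 1/(2\kappa I)\qquad\text{for all }v\in V .
\end{equation}
In this case let $W(V)=\kappa\tau\hat V\cap\kappa\conv\hat V$, the intersection of a sumset and a scaled polytope. We use three further terms.
\begin{itemize}
\item $\Theta$ is \emph{complete} if every integer combination of $\hat V$ in $\kappa\conv\hat V$ belongs to $W(V)$.
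\item A set $U=\spn S$, with $S\subseteq2G^2V$ dissociated, is \emph{sparse} if $W(V)$ contains $I$ vectors whose pairwise differences are outside $\kappa^2\tau\hat U$.
\item A \emph{move} is a nonzero local vector $w$ that is available at $x$ and satisfies $|w|\le2G^2$ and $Aw\in2G^2V$. A \emph{packing} is a set of moves with disjoint supports.
\end{itemize}
For a \emph{price} $p\in\R^D$ we write $c_p(w)=cw-p\hat w$. The next three lemmas are proved in Section~\ref{sec:str}.

\begin{lemma}\label{lem:extend}
Let $\Theta$ fit $V$ and $|\Theta|<k$. If $\Theta$ is not complete, it has a \emph{proper extension}: one can append a character so that the list still fits $V$ and the new coordinate of $\hat v$ is not a linear function of the old ones on $V$.
\end{lemma}

\begin{lemma}\label{lem:price}
Let $\Theta$ fit $V$ and be complete, and let $\tau^{20}\le m\le Q^{O(r)}$ be an integer. There are a price $p$, a power of two $\gamma$, a set $E$ of $\lesssim m$ variables, and a set $U$ that is sparse or empty, such that the moves avoiding $E$ satisfy:
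\begin{enumerate}
\item[(a)] each has $c_p(w)\ge-\gamma$;
\item[(b)] each packing of them has total $c_p$-cost at least $-m\gamma$;
\item[(c)] if $c_p(w)\le\kappa\gamma$, then $Aw\in U$.
\end{enumerate}
Moreover, $\gamma$, $1/\gamma$ and $\|p\|_\infty$ are at most $2^\zeta$ for a known bound $\zeta=Q^{O(r)}$.
\end{lemma}

\begin{lemma}\label{lem:few}
Let $V_0\supseteq V_1\supseteq\cdots$ be type sets. Starting from the empty list, let $\Theta_j$ arise from $\Theta_{j-1}$ by zero or more proper extensions for $V_j$. Then $|\Theta_j|<k$ for all $j$. Moreover, for $\lambda\lesssim1$ there are no sets $U_0,\dots,U_{k-1}$ such that each $U_j$ is sparse for $(V_j,\Theta_j)$ and $V_{j+1}\subseteq\lambda U_j$.
\end{lemma}

\paragraph*{The Search Tree}
The algorithm builds a tree of depth $k$. At depth $j$ it uses the numbers $m=\tau^{20}\kappa^{4j}$ and $\omega=2G^4(8G)^j$. A node stores the following data.
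\begin{itemize}
\item A set $F$ of \emph{open} variables. The others are \emph{closed}. A step is open if it is supported on $F$.
\item For each brick a nonempty list of \emph{patterns}, which are assignments to its closed variables. Any two differ in at most $\omega$ places, and each comes with a completion in $X_i$. Let $Y_i$ be the set of points of $X_i$ with a listed pattern, and let $Y=\prod_iY_i$.
\item A list $\Theta$ and a map $\Phi(z)=\sum_i\Phi_i(z_i)$ from $Y$ to $\Z^D$.
\item A center $\xi_0\in\Z^D$ and a norm $\|\cdot\|$ on $\R^D$. The \emph{window} is $\{\xi\in\Z^D:\|\xi-\xi_0\|\le\kappa\}$.
\end{itemize}
The map $\Phi$ will always be \emph{linear along open variables}. By this we mean that $g\mapsto\hat g$ extends from the open steps to a homomorphism on the lattice they generate, and that this homomorphism maps $z'-z$ to $\Phi(z')-\Phi(z)$ whenever $z,z'\in Y$ have the same patterns.

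\begin{definition}\label{def:correct}
A node is \emph{correct} for a type set $V$ if $\Theta$ fits $V$ and there are a point $\bar x\in Y$ and a set $H$ of at most $m$ bricks such that:
\begin{enumerate}
\item[(1)] $\bar x$ agrees with $x$ outside $H$, and $|\bar x-x|\le m\omega$.
\item[(2)] All open steps have their type in $V$. For $i\notin H$ and $z,z'\in Y_i$, so do all steps $g\sqsubseteq z'-z$, and $\Phi_i(z')-\Phi_i(z)=\sum_g\hat g$ for every decomposition of $z'-z$.
\item[(3)] $\|\Phi(\bar x)-\xi_0\|\le1$, and $\|\Phi_i(z')-\Phi_i(z)\|\le(1+|z'-z|/\omega)/m$ for all $i$ and $z,z'\in Y_i$.
\end{enumerate}
\end{definition}

At the root all variables are open, $\Theta$ is empty, $\Phi(z)=Az$, $\xi_0=0$, and the norm is $\|\cdot\|_\infty/(\Delta m\omega)$. The root is correct for the largest type set, with $\bar x=x$ and $H=\emptyset$.

\paragraph*{One Round}
A node of depth less than $k$ is processed in five stages.

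\emph{1. Lifting.} Branch over all ways to append zero or more characters that are small on the types of all open steps, keeping $|\Theta|<k$. For a new character, fix one stored completion $a_i$ in each brick. The new coordinate of $\Phi_i(z)$ is $\pi(a-a_i)+\pi(z-a)$. Here $a$ is the stored completion of the pattern of $z$, and $\pi(a-a_i)$ refers to a fixed decomposition. By Lemma~\ref{lem:path}, $\Phi$ stays linear along open variables. Append $0$ to $\xi_0$. Replace the norm by its maximum with $1/(m\kappa\nu)$ times the absolute value of the new coordinate.

\emph{2. Pricing.} Branch over the powers of two $\gamma\in[2^{-\zeta},2^\zeta]$ and put $\Gamma=m\gamma$. For $q\in\mathcal B=[-2^\zeta,2^\zeta]^D$, $z\in Y$ and $\xi\in\Z^D$ define
\begin{align*}
\psi(q)&=\min_{z'\in Y}\,(cz'-q\Phi(z')),\\
R_q(z)&=cz-q\Phi(z)-\psi(q),\\
\delta_\xi(q)&=\max_{q'\in\mathcal B}\,(\psi(q')+q'\xi)-\psi(q)-q\xi .
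\end{align*}
Both $R_q(z)$ and $\delta_\xi(q)$ are nonnegative and convex in $q$. For each $\xi$ in the window, compute a point $q_\xi$ and a centered ellipsoid $K_\xi$ with
\[
q_\xi+K_\xi\ \subseteq\ \{q\in\mathcal B:\delta_\xi(q)\le\Gamma\}\ \subseteq\ q_\xi+\beta K_\xi,\qquad \beta=D^{O(1)} .
\]
Let $\|v\|_\xi=\max_{e\in K_\xi}ev/\Gamma$ and $\|v\|'_\xi=\max\{\|v\|,\|v\|_\xi\}$. The \emph{cell} of $\xi$ consists of the integer points $\xi+v$ with $\|v\|'_\xi\le1/\kappa$. Choose a maximal set of window points with pairwise disjoint cells, and branch over its members $\xi$. The child gets the center $\xi$ and the norm $\kappa^{-5}\|\cdot\|'_\xi$. Put $q=q_\xi$ and compute $y\in Y$ with $R_q(y)=0$.

\emph{3. New open variables.} Let $\eps=\gamma/(\kappa^2\omega)$ and $M=\kappa^3m\omega$. Every open step available at $y$ has $c_q(g)\ge0$. Call it \emph{cheap} if $c_q(g)\le G\eps$. Repeat the following $M$ times: choose a maximal family of disjoint cheap steps that avoid the blocked variables and have dissociated types, and then \emph{block} their variables. We call these families \emph{reserves}.

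A cheap step is \emph{free} if it avoids all blocked variables and $c_q(g)\le\eps$. Two variables of brick $i$ are in the same \emph{class} if their columns in $B_i$ agree, so a brick has at most $G$ classes. For each class choose a maximal disjoint family of free steps that meet it. The class is \emph{abundant} if this family has more than $2G^2$ members. The open set $F'\subseteq F$ of the child consists of the variables that lie in an abundant class and in some free step.

\emph{4. New patterns.} For $z,z'\in Y_i$ and $v=\Phi_i(z')-\Phi_i(z)$, define the pseudometric
\[
\rho(z,z')=|c(z'-z)-qv|+\Gamma\|v\|_\xi .
\]
Consider the assignments to the variables of brick $i$ outside $F'$ that differ from $y$ in at most $4G\omega$ places. Among those with the same images under $A_i$ and $B_i$, take the cheapest. Look for a completion $a\in Y_i$ with $|a-y_i|\le4G\omega$. List the assignment if there is one and the one found has $\rho(y_i,a)\le\gamma/\kappa$. Also list the pattern of $y_i$, with completion $y_i$. This defines $Y'\subseteq Y$.

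\emph{5. Local search.} Compute a solution of the core that is at least as good as every solution within $\ell_1$-distance $M$ of $y$, if there is such a solution.

The algorithm returns the best solution found in the whole tree.

\paragraph*{Correctness}
We first show that the new open variables allow only cheap changes.

\begin{lemma}\label{lem:swap}
Every step $g$ supported on $F'$ is a signed sum of $\lesssim1$ cheap steps that avoid the blocked variables.
\end{lemma}
\begin{proof}
Suppose first that $g$ has entries in $\{0,\pm1\}$ and that there are pairwise disjoint free steps $h_e$, one for each $e\in\supp g$, with $e\in\supp h_e$. Let $w$ be the sum of the $h_e$ that agree with $g$ at $e$, and let $w'$ be the sum of the others. Then $w'+g$ and $w-g$ are available at $y$ and use only unblocked open variables. Decompose both into steps. These have nonnegative $c_q$-costs, whose total is $\sum_ec_q(h_e)\le G\eps$. So they are cheap, and $g=(w'+g)-w'$ has the required form.

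In general, write $g$ as a sum of at most $G$ vectors $\pm\mathbf 1_e$, and fix a free step through each such $e$. Give each term its own twin $e'$ in the class of $e$, together with a free step through $e'$ that is disjoint from all steps chosen so far. Abundance allows this, because at most $2G^2$ variables must be avoided. Now $g=\sum\pm\mathbf 1_{e'}+\sum\pm(\mathbf 1_e-\mathbf 1_{e'})$. The first case applies to the first sum and to each term of the second.
\end{proof}

\begin{lemma}\label{lem:round}
Let a node be correct for $V$ after Stage~1, with $\Theta$ complete, and let $p,\gamma,E,U$ be given by Lemma~\ref{lem:price}. If $U=\emptyset$, then Stage~5 finds $x$ in some branch. Otherwise some child is correct for $V'=V\cap\lambda U$, where $\lambda\lesssim1$.
\end{lemma}
\begin{proof}
We follow the branch with this $\gamma$.

\emph{A nearly optimal point close to $x$.}
Let $H_1$ consist of $H$, the bricks that meet $E$, and the other bricks that contain a packing of $c_p$-cost below $-\gamma$. By Lemma~\ref{lem:price}(b), $|H_1|\lesssim m$. Take $z\in Y$ with $R_p(z)=0$ and decompose $z-\bar x$. In the bricks of $H_1$, add to $\bar x$ all steps that meet a closed variable, $E$, or $\supp(\bar x-x)$. The result $x^*$ lies in $Y$ and agrees with $x$ outside $H_1$. Its distances from $\bar x$ and $x$ are $\lesssim m\omega$. The remaining steps form a packing that avoids $E$. Hence $R_p(x^*)\le\Gamma$, by~(2) and Lemma~\ref{lem:price}(b). By~(3), the point $\xi^*=\Phi(x^*)$ is in the window.

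\emph{The price $q$ is close to $p$.}
Let $\xi$ be in the window and $\delta_\xi(q_0)=0$. For $q'\in\mathcal B$, convexity gives $\delta_\xi\le\Gamma$ at the point $q_0+(q'-q_0)\Gamma/(\Gamma+\delta_\xi(q'))$. Therefore
\begin{equation}\label{eq:width}
|(q'-q_0)v|\le2\beta\,(\Gamma+\delta_\xi(q'))\,\|v\|_\xi\qquad\text{for all }v .
\end{equation}
For $\|v\|_\xi\le1/\kappa$ the right side is at most $(\Gamma+\delta_\xi(q'))/4$. The function $\delta_{\xi+v}$ equals $\delta_\xi(q')-(q'-q_0)v$ minus the minimum of this expression, and that minimum lies in $[-\Gamma/4,0]$. So $\Gamma+\delta_{\xi+v}$ and $\Gamma+\delta_\xi$ agree up to a factor $2$.

By maximality, the cell of $\xi^*$ meets the cell of a chosen point $\xi$. We follow its branch. Then $\Gamma+\delta_\xi$ and $\Gamma+\delta_{\xi^*}$ agree up to a factor $4$. By~\eqref{eq:width} this gives $\|\cdot\|_\xi\lesssim\|\cdot\|_{\xi^*}$. The difference $R_{q'}(x^*)-\delta_{\xi^*}(q')$ does not depend on $q'$. It is nonnegative where $\delta_{\xi^*}$ vanishes, and it is at most $\Gamma$ at $p$. Hence it lies in $[0,\Gamma]$, and $\delta_{\xi^*}(p)\le\Gamma$. It follows that $\delta_\xi(p)$ and $\delta_{\xi^*}(q)$ are at most $7\Gamma$. Altogether,
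\begin{equation}\label{eq:close}
\|\xi^*-\xi\|'_\xi\le1,\qquad R_q(x^*)\le8\Gamma,\qquad |(p-q)v|\lesssim\Gamma\|v\|_\xi\quad\text{for all }v .
\end{equation}
In particular, going from $z$ to $z'$ in $Y_i$ changes $R_p$ by $\lesssim\rho(z,z')$ in absolute value.

\emph{Weights.}
Let $w_1,w_2,\dots$ be disjoint local vectors with $y+w_l\in Y$, such that in each brick all but at most one are open steps. Any subset of them can be added to $y$ within $Y$, and the changes $v_l=\Phi(y+w_l)-\Phi(y)$ add up. Each $cw_l-qv_l$ is nonnegative. Call $\rho(y_i,y_i+w_l)$ the \emph{weight} of $w_l$. We claim that
\begin{equation}\label{eq:weights}
\text{the total weight is }\lesssim\Gamma+R_q\Big(y+\sum\nolimits_lw_l\Big).
\end{equation}
Let $e\in K_\xi$. The function $R_{q'}(y)-\delta_\xi(q')$ is affine in $q'$. It is at most $0$ at $q$ and at least $-\Gamma$ at $q-e$, so $R_{q+e}(y)\le2\Gamma$. Add to $y$ the $w_l$ with $ev_l>0$. Since $R_{q+e}\ge0$, we get $\sum_l(ev_l)^+\le2\Gamma+R_q(y+\sum_lw_l)$. Summing over the $2D$ signed semi-axes $e$ of $K_\xi$ proves~\eqref{eq:weights}.

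By~\eqref{eq:weights}, all reserves together have weight $\lesssim\Gamma+M\eps\lesssim M\eps$. So at least half of them have weight $\lesssim\eps$; call these \emph{light}. An unblocked cheap step has its type in $\spn S$ for the types $S$ of every reserve. With Lemma~\ref{lem:swap} and a light reserve, we get $|c_q(g)|+\Gamma\|\hat g\|_\xi\lesssim\eps$ for every step $g$ on $F'$. Thus $\rho(z,z')\lesssim\eps|z'-z|$ if $z,z'\in Y_i$ agree outside $F'$.

More generally, let $z,z'\in Y_i'$, and let $a,a'$ be the stored completions of their patterns. The local vector $(z'-a')-(z-a)$ is supported on $F'$ and has norm at most $|z'-z|+8G\omega$. Since $\rho(a,a')\le2\gamma/\kappa$, linearity along open variables yields
\begin{equation}\label{eq:lip}
\rho(z,z')\lesssim(\gamma/\kappa)\,(1+|z'-z|/\omega).
\end{equation}

\emph{Conditions (1) and (3).}
Decompose $x^*-y$. In each brick, merge the steps that meet a closed variable into one \emph{head}, of norm at most $G\omega$. The heads and the remaining open steps are the \emph{pieces}. By~\eqref{eq:close} and~\eqref{eq:weights} their total weight is $\lesssim\Gamma$. Let $H_2$ consist of $H_1$ and the bricks whose pieces weigh more than $\eps\omega$. Let $H'$ consist of $H_2$ and the bricks with more than $\omega$ blocked variables. Then $|H_2|\lesssim\kappa^2m$ and $|H'|\lesssim\kappa^3m$.

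An open piece that is not supported on $F'$ has $c_q(g)>\eps$, or meets a blocked variable, or is free and meets a class that is not abundant. A piece of the last kind meets the maximal family of that class. So a brick has at most $G\cdot2G^3\le\omega$ of them.

Let $i\notin H'$, so that $x_i^*=x_i$. Adding to $y_i$ the pieces not supported on $F'$ gives a point $a\in Y_i$ that agrees with $x_i$ outside $F'$. It satisfies $|a-y_i|\le4G\omega$ and $\rho(y_i,a)\le\eps\omega$. Since $x$ is the unique optimum, this assignment is the cheapest with its images under $A_i$ and $B_i$. Any completion $a'$ found in Stage~4 has $\rho(y_i,a')\lesssim\eps\omega=\gamma/\kappa^2$ and passes the test. Hence $x_i\in Y_i'$, and we put $\bar x_i'=x_i$.

For $i\in H'$, let $\bar x'_i$ be $y_i$ plus the pieces supported on $F'$. Then $\bar x'\in Y'$ and
\[
|\bar x'-x^*|\lesssim|H'|\omega+\Gamma/\eps+M\lesssim\kappa^3m\omega .
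\]
This proves~(1) for the child, whose parameters are $\kappa^4m$ and $8G\omega$. We have $\|\Phi(\bar x')-\xi^*\|\lesssim\kappa^3$ by~(3) for the parent, and $\|\Phi(\bar x')-\xi^*\|_\xi\lesssim1$ by the bound on the weights. With~\eqref{eq:close} this gives the first part of~(3). The second part follows from~(3) for the parent and from~\eqref{eq:lip}.

\emph{Cheap steps from $x$ to $y$.}
Let $T_0=E\cup\supp(x^*-x)$. Obtain $T$ from $T_0$ by adding the supports of those pieces in $H_2$ that are heads, weigh more than $\eps$, or meet $T_0$. Then $|T|\lesssim\kappa^2m\omega$, so $|T|<M/2$. We claim that $\supp(y-x)\setminus T$ is covered by a packing $P$ of steps $h\sqsubseteq y-x$ that have their type in $V$, avoid $E$, and satisfy $c_p(h)\le2\gamma$. In the bricks of $H_2$, take the negatives of the other pieces. In a brick $i\notin H_2$, take any decomposition of $y_i-x_i$. Its total $c_p$-cost is $\lesssim\eps\omega$ and hence at most $\gamma$. Every subfamily costs at least $-\gamma$, so each step costs at most $2\gamma$.

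If $U=\emptyset$, then $P$ is empty by Lemma~\ref{lem:price}(c). So $|y-x|\le M$ and Stage~5 finds $x$. From now on let $U$ be sparse. In particular $0\in U=-U$.

\emph{Condition (2).}
Some light reserve avoids $T$. Let $g$ be one of its steps, and let $w$ be the sum of the steps of $P$ that meet $g$. Each of $w$ and $w+g$ is zero or a move avoiding $E$, of $c_p$-cost at most $(2G+1)\gamma$. By Lemma~\ref{lem:price}(c), $Ag\in2U$. Lemma~\ref{lem:swap} now shows that all steps on $F'$ have their type in $\lambda U$, for some $\lambda\lesssim1$.

Next let $i\notin H'$ and $z\in Y_i'$. We claim that every step $h\sqsubseteq z-x_i$ has $c_p(h)\le2\gamma$. Extend $h$ to a decomposition. Add to $x_i$ the step $h$ and all steps not supported on $F'$. The result is in $Y_i'$ and at distance $\lesssim\omega$ from $x_i$. By~\eqref{eq:lip} these steps cost at most $\gamma$ in total. Those other than $h$ cost at least $-\gamma$ in total, and the claim follows.

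Finally let $g\sqsubseteq z'-z$ be a step, with $z,z'\in Y_i'$. Choose sums $w\sqsubseteq z-x_i$ and $w'\sqsubseteq z'-x_i$, of at most $G$ steps each, such that $x_i+w$ agrees with $z$ and $x_i+w'$ agrees with $z'$ on $\supp g$. Then each of $w$, $w+g$ and $w'-g$ is zero or a move avoiding $E$. By Lemma~\ref{lem:price}(a),
\[
c_p(w+g)=c_p(w)+c_p(w')-c_p(w'-g)\le(4G+1)\gamma .
\]
So $Ag=A(w+g)-Aw\in2U$. Membership in $V$ and the formula for $\Phi_i$ are inherited from the parent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Start at the root. At a node that is correct for $V$, make $\Theta$ complete by proper extensions. By Lemmas~\ref{lem:extend} and~\ref{lem:few} this succeeds with fewer than $k$ characters in total, so it is a branch of Stage~1. The node stays correct: (2) follows from Lemma~\ref{lem:path}, and (3) holds because the new coordinates are $\lesssim\nu$ in absolute value. Now apply Lemma~\ref{lem:round} and continue with the correct child. By Lemma~\ref{lem:few}, one of the first $k$ rounds has $U=\emptyset$. So the algorithm finds $x$.

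We count the nodes through their windows. For any norm and $\lambda\ge1$, the centered ball of radius $\lambda$ has at most $(2\lambda+1)^D$ times as many integer points as the unit ball. To see this, take a maximal subset of its integer points with pairwise distances above $1$ and compare volumes. Hence the window of a child is at most $\kappa^{O(r)}$ times as large as its cell. For fixed $\gamma$ these cells are disjoint and lie within distance $2\kappa$ of $\xi_0$. So Stage~2 multiplies the total size of the windows by $\kappa^{O(r)}$, including the choice of $\gamma$. Each character contributes another factor $\kappa^{O(r)}$ for its choice and its coordinate. The window of the root has size $\tau^{O(r)}$. The tree therefore has $Q^{O(rk+r^2/k)}$ nodes. All windows also fit into boxes with that many integer points, since the first $r$ coordinates are bounded by $\kappa^{O(k)}\tau^{20}$ and the others by $\kappa^{O(r)}$. So they can be enumerated.

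It remains to bound the work at a node. Consider a cheapest vector of norm at most $h$ on given variables of a brick, with given images under $A_i$ and $B_i$. The usual dynamic program finds it in time $\nu(h\Delta)^{O(r+s)}$. This implements all searches for steps and patterns in time $Q^{O(k(r+s))}$, which also bounds the lengths of the lists. To evaluate $\psi(q)$, we start at each stored completion and repeatedly apply a best open step. Each application closes a $1/\nu$ fraction of the gap, so polynomially many suffice. With this oracle, the ellipsoid method~\cite{GLS} computes the maximum in $\delta_\xi$ and the approximate L\"owner--John ellipsoid $K_\xi$ in polynomially many calls. All numbers have $Q^{O(r)}$ bits.

For Stage~5 we tabulate, for each brick and each $v\in[-M\Delta,M\Delta]^r\cap\Z^r$, a cheapest $z\in X_i$ with $A_i(z-y_i)=v$. If $s\le r$, we add the restriction $|z-y_i|\le M$ and use the dynamic program. If $s>r$, we use the algorithm of~\cite{EW}, which solves a bounded ILP with $r+s$ equations with parameter dependence $((r+s)\Delta)^{O((r+s)^2)}=Q^{O(s)}$. A dynamic program over the bricks, with partial sums in the same box, combines the tables. Since $M=Q^{O(k+r/k)}$, the total time is
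\[
Q^{O(k(r+s)+r^2/k)}=Q^{O(r\sqrt{r+s}+s)} .\qedhere
\]
\end{proof}

We remark that the two terms of this exponent pull in opposite directions. Every round multiplies $m$ and $\omega$ by a power of $Q$. Fewer rounds need more progress per round, and so more exceptions in Lemma~\ref{lem:price}. To reach $Q^{O(r)}$ by this method, one would have to run about $r$ rounds without these losses accumulating.

\section{The Augmentation Algorithm}\label{sec:aug}
We return to the $n$-fold ILP. Let $\bar\ell\le0\le\bar u$ be integral or infinite bounds. A \emph{good direction} is an integer vector $w$ with $\mathcal Aw=0$ and $\bar\ell\le w\le\bar u$ such that $c^Tw\ge c^Tg$ for $g=0$ and for every Graver element $g$ within these bounds. Let $T=(rs\Delta)^{O(rs\sqrt{r+s}+s^2)}$.

\begin{lemma}\label{lem:dynamic}
After initialization in time $T\cdot nt\log(nt)$, a good direction with at most $\nu$ nonzero entries can be maintained in time $T\log(nt)$ per change of a bound.
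\end{lemma}
\begin{proof}
Let $N=Q^{O(r)}$ bound the norms of the Graver elements. For every type in $[-G\Delta,G\Delta]^r$, rank the bricks by their most profitable step of this type within the bounds. Mark the best $2N$, or all ranked bricks if there are fewer. A Graver element splits into at most $N$ steps. Replace each step in an unmarked brick by the best step of the same type in a brick that is marked for this type and not yet used. The result has norm at most $NG$ and no smaller profit.

A variable $e$ offers $\bar u_e$ unit increases and $-\bar\ell_e$ unit decreases. In each marked brick, keep the $NG$ most profitable units for each sign and each column of $\binom{A_i}{B_i}$. By exchanging units, these suffice for a vector of norm $NG$. Every subset of them respects the bounds. With one binary variable per unit, and the negated profit as its cost, we obtain a core with at most
$2N(2G\Delta+1)^r\cdot2NG(2\Delta+1)^{r+s}=Q^{O(r)}$ variables. Its optimum is a good direction, and Theorem~\ref{thm:core} finds it.

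We keep a balanced search tree of variables for each brick, column and sign, and one of bricks for each type. When a bound changes, we recompute the best steps of its brick from the $G$ best units per column and sign, and we update the trees. This takes time $Q^{O(r+s)}\log(nt)$. Then we read off the new core and solve it.
\end{proof}

\paragraph*{Initial Solution and Infinite Bounds}
We use two reductions of~\cite[Sections~4 and~5]{JLR}. First, a feasible and bounded $n$-fold ILP has an optimum of $\ell_1$-norm at most $(rs\Delta)^{O(rs)}(|b|+nt2^L)$, so infinite bounds can be replaced by this value. Second, for finite bounds, feasibility reduces to optimizing an $n$-fold ILP with the same $r,s,\Delta$, with $t+r+s$ variables per brick, and with a known feasible solution. After both reductions all numbers have $L'=O(L+\log(nt)+rs\log(rs\Delta))$ bits.

\begin{theorem}\label{thm:main}
An $n$-fold ILP can be solved deterministically in time
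\[
(rs\Delta)^{O(rs\sqrt{r+s}+s^2)}L^2\cdot nt\log^3(nt).
\]
\end{theorem}
\begin{proof}
By the two reductions we may assume finite bounds and a feasible solution $z$. For each of the $O(L')$ powers of two $\lambda\le\|u-\ell\|_\infty$, maintain a good direction $w_\lambda$ for the bounds $\lceil(\ell-z)/\lambda\rceil$ and $\lfloor(u-z)/\lambda\rfloor$. Repeatedly add the most profitable vector $\lambda w_\lambda$ to $z$.

The difference between an optimum and $z$ is a sign-compatible sum of fewer than $2nt$ integer multiples of Graver elements~\cite{CFS}. Rounding the best multiple down to a power of two loses at most half of its profit. So each iteration closes a $1/(4nt)$ fraction of the gap, and $O(ntL')$ iterations suffice. An iteration changes at most $\nu$ variables in $O(L')$ copies of the data structure. By Lemma~\ref{lem:dynamic} the total time is as claimed.

Finally, compute a good direction for the bounds $\ell-z$ and $u-z$ of the original instance. If it has profit zero, then $z$ is optimal. Otherwise the artificial bounds contain no optimum, so the instance is unbounded.
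\end{proof}

Giving every variable its own brick, with $B_i=(0)$, yields the following.

\begin{corollary}\label{cor:few}
An ILP with $r$ equations, $n$ variables, arbitrary variable bounds and matrix entries bounded by $\Delta$ can be solved in time $(r\Delta)^{O(r^{3/2})}L^2\cdot n\log^3n$.
\end{corollary}

\section{Bounds on Lifts and Prices}\label{sec:str}
It remains to prove the three structural lemmas. These are existence statements, and the algorithm carries out none of the constructions below.

\begin{proof}[Proof of Lemma~\ref{lem:extend}]
Let $S$ be a maximal dissociated sequence in $V$, and let $\hat S$ be the matrix of its lifts. For $v\in V$ write $\hat v=\hat S\alpha(v)$, where $\alpha(v)$ has entries in $\{0,\pm1\}$ and is a unit vector for $v\in S$. Let $\Lambda$ be the lattice of integer vectors in $\ker\hat S$.

Suppose that $\Lambda$ is zero or has covering radius at most $d^2\tau$. An integer combination of $\hat V$ in $\kappa\conv\hat V$ equals $\hat S\alpha=\hat S\alpha'$, with $\alpha$ integral and $\|\alpha'\|_\infty\le\kappa$. After changing $\alpha$ by a vector of $\Lambda$ we have $\|\alpha-\alpha'\|_2\le d^2\tau$. Then $|\alpha|\le\kappa\tau$, so $\Theta$ would be complete.

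By Theorem~\ref{thm:transfer} there is therefore a nonzero $h\in\ker\hat S$ with $\|h\|_2\le1/(d\tau)$ that is integral on $\Lambda$. The map $\hat S\alpha\mapsto h\alpha\bmod1$ is a well-defined homomorphism to $\R/\Z$, and it extends to $\Z^D$. So there is $(\vartheta,\vartheta')\in\R^r\times[0,1)^{D-r}$ such that
$f(v)=(\vartheta,\vartheta')\hat v-h\alpha(v)$ is an integer for all $v\in V$. The function $f$ is not linear in $\hat v$, because $h$ is not in the row space of $\hat S$. For $\theta^\circ=\vartheta+\sum_l\vartheta'_l\theta_l^\circ$, inequality~\eqref{eq:fit} gives
\[
|\theta^\circ v-f(v)|\le\frac1\tau+\sum_{l\le|\Theta|}\frac{2^{l-1}}\tau=\frac{2^{|\Theta|}}\tau .
\]
Reduce $\theta^\circ$ modulo $\Z^r$, which changes $f$ by an integral linear function. Round it to a character $\theta$. Since $rG\Delta/\kappa^2\le1/(2\kappa)$, this character is small on $V$ and $\rd{\theta v}=f(v)$.
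\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
Suppose that $k$ characters are appended, and let $V$ be the type set for which $\theta_l$ was appended. Fix $a\in\{0,\dots,I-1\}$. Since the extension was proper, some real combination of the lifts of at most $2r$ elements of $V$ has the value $-a/I$ in the coordinate of $\theta_l$ and $0$ in all earlier coordinates. Round its coefficients down, and let $v_{l,a}\in\Z^r$ be the resulting combination of types. Then $\|v_{l,a}\|_\infty\le2rG\Delta$. By~\eqref{eq:fit}, modulo $1$ and up to an error of $r/(\kappa I)$, the number $\theta_{l'}^\circ v_{l,a}$ is $a/I$ for $l'=l$ and $0$ for $l'<l$. The $I^k$ sums $\sum_lv_{l,a_l}$ are therefore distinct: two of them are separated by $\theta_l^\circ$, where $l$ is the first index at which they differ. But they lie in a box with fewer than $\kappa^r$ integer points, a contradiction.

For the second claim, let $u_{j,1},\dots,u_{j,I}\in W(V_j)$ witness that $U_j$ is sparse. Consider the first $r$ coordinates of the $I^k$ sums $\sum_ju_{j,a_j}$. They take at most $(2k\kappa G\Delta+1)^r<\kappa^{2r}$ values, so two sums coincide there. Let $j$ be the first index with $a_j\ne a_j'$. Restrict the vectors of index at least $j$ to the coordinates of $\Theta_j$. Then $\sum_{l\ge j}(u_{l,a_l}-u_{l,a_l'})$ is an integer vector in $2k\kappa\conv\hat V_j$ whose first $r$ coordinates vanish. By~\eqref{eq:fit} its other coordinates are at most $k/I<1$ in absolute value, so it is zero. Hence
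\[
u_{j,a_j}-u_{j,a_j'}\in2k\kappa\tau\hat V_{j+1}\subseteq\kappa^2\tau\hat U_j ,
\]
which contradicts the choice of these vectors.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:price}]
Give each move the cost $c'(w)=cw-1/(2\nu)$, and put $c'_p(w)=c'(w)-p\hat w$. Costs and lifts of packings are sums over their members. Since $x$ is the unique optimum and $c$ is integral,
\begin{equation}\label{eq:opt}
\text{no packing with lift zero has negative $c'$-cost.}
\end{equation}
A \emph{mixture} $\mu$ is a probability distribution on packings whose expected lift is zero. We write $\mu(J)$ for the expected number of moves from a set $J$, and $\mu(\neg U)$ for the expected number with type outside $U$. Let $\mu^*$ be a mixture of minimum expected cost $c^*$. Put $M_2=\kappa^3I\tau$ and $M_1=\kappa M_2^2$. For $\Gamma>0$, call $U$ \emph{$\Gamma$-good} if $\mu(\neg U)\le M_1$ for every mixture of cost at most $c^*+\Gamma$. Given $p$ and $\Gamma$, the \emph{loss} of a move is $(c_p'(w))^+$ and its \emph{gain} is $\min\{\Gamma,(-c_p'(w))^+\}$.

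\medskip\noindent
\textbf{Claim.} \emph{Suppose that no sparse set is $2\Gamma$-good and that $c_p'(P)\ge c^*-\Gamma$ for all packings $P$. Then the expected gain under $\mu^*$ is at most $M_1\Gamma$.}
\medskip

We assume the contrary and construct a packing that violates~\eqref{eq:opt}.

\emph{A rich mixture.}
Start with an empty sequence $S$. While $\spn S$ is not $2\Gamma$-good, take a mixture $\mu$ that witnesses this. Draw a move $w$ with type outside $\spn S$, with probability proportional to $\mu(w)$, and append its type to $S$. The sequence stays dissociated, so the process stops after at most $d$ draws. Pad the list of witnesses with copies of $\mu^*$ to length $d+1$, and let $\bar\mu$ be the expectation of their average. This mixture has cost at most $c^*+2\Gamma$ and gain at least $M_1\Gamma/(d+1)$. For every fixed set $U'$ of types,
\begin{equation}\label{eq:spread}
\Pr[S\not\subseteq U']\le(d+1)\,\bar\mu(\neg U')/M_1 .
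\end{equation}
The members of a packing $P$ with negative $c_p'$-cost form a packing too. So the loss of $P$ is at most $c_p'(P)-c^*+\Gamma$, and the expected loss under $\bar\mu$ is at most $3\Gamma$.

\emph{Sampling.}
Let $\eta=1/(72G^2)$. Make $9\nu$ independent draws, each of which yields the move $w$ with probability $\eta\bar\mu(w)/\nu$ and possibly yields nothing. Keep a move if it is disjoint from all earlier draws. Let $\Omega_1$ be the moves kept in the first $\nu$ draws, and let $\Omega_2$ be the other moves kept.

Fix a set $J$ of moves. The moves through any one variable have $\bar\mu$-mass at most $1$. So a draw intersects moves of $J$ of mass at most $2G^2$, and these masses sum to at most $\bar\mu(J)/4$ in expectation. By the Chernoff bound, half of the mass of $J$ is never intersected, except with probability $\exp(-\Omega(\bar\mu(J)/G^2))$. As long as half remains, each draw adds a member of $J$ with probability at least $\eta\bar\mu(J)/(2\nu)$. Further Chernoff bounds show that
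\begin{equation}\label{eq:sample}
\tfrac14\eta\bar\mu(J)-\lambda\le|\Omega_1\cap J|\le2\eta\bar\mu(J)+\lambda,\qquad|\Omega_2\cap J|\ge2\eta\bar\mu(J)-\lambda
\end{equation}
fails with probability $O(\exp(-\Omega(\lambda/G^2)))$.

We need~\eqref{eq:sample} for the sets defined by a halfspace condition on $\hat w$, by a threshold on the gain, or by having a type outside $\spn{S'}$ for a dissociated sequence $S'$ of types of moves. There are at most $(2\nu)^{2G^2}$ moves, so the logarithm of the number of these sets is $\lesssim1$. The expected loss of $\Omega_1\cup\Omega_2$ is at most $27\eta\Gamma\le\Gamma/2$. Hence, for some $\lambda\lesssim1$, we can fix an outcome that satisfies~\eqref{eq:sample} for all these sets and has loss at most $\Gamma$.

\emph{Compensation.}
All lifts of moves lie in $Z=2G^2\conv\hat V$. Let $e$ be a linear functional bounded by $1$ on $Z$. Since $\bar\mu$ has expected lift zero, $\sum_w\bar\mu(w)(e\hat w)^+=\sum_w\bar\mu(w)(-e\hat w)^+$. Integrating~\eqref{eq:sample} over the thresholds in $[0,1]$ therefore gives
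\[
\sum_{w\in\Omega_1}(-e\hat w)^+\le\sum_{w\in\Omega_2}(e\hat w)^++2\lambda .
\]
By separation, the negated lift of any subset of $\Omega_1$ lies in $\sum_{w\in\Omega_2}[0,\hat w]+2\lambda Z$. Each point of this zonotope has a representation with at most $D$ fractional coefficients. So every subset of $\Omega_1$ can be completed from $\Omega_2$ to a packing with lift in $(2\lambda+D)Z$.

\emph{Switches.}
Remove from $\Omega_1$, one after another, $2dM_2$ maximal families with dissociated types $S_1,S_2,\dots$. At most $2d^2M_2$ members of $\Omega_1$ have their type outside $\spn{S_l}$. So $\bar\mu(\neg\spn{S_l})\lesssim M_2$ by~\eqref{eq:sample}. By~\eqref{eq:spread} and a union bound, some outcome $S$ of the first process is contained in every $\spn{S_l}$. The set $U=\spn S$ is $2\Gamma$-good, and therefore it is not sparse.

For every $v\in\pm S$, each removed family has a \emph{default} subset and an \emph{alternative} subset such that passing from the first to the second adds $\hat v$ to the lift. A \emph{switch} consists of one family for each $v\in\pm S$, with its default subset. Form $M_2$ disjoint switches and discard the unused families. Our \emph{items} are the switches, the single moves left in $\Omega_1$, and the moves of a completion from $\Omega_2$. Their total lift is in $(2\lambda+D)Z$. By~\eqref{eq:sample}, the single moves have total gain at least
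\[
\Big(\frac{\eta M_1}{4(d+1)}-\lambda-2d^2M_2\Big)\Gamma\ge M_2\Gamma .
\]

\emph{The exchange.}
Represent a switch by the vector (lift, $1$, $0$) and a single move by (lift, $0$, gain). Subtract the mean, and apply Theorem~\ref{thm:steinitz} with the unit ball $2d^2Z\times[-1,1]\times[-\Gamma,\Gamma]$ in its span. Cut the resulting order into $I$ segments of nearly equal length. Every segment contains at least $M_2/(2I)-4(D+2)\ge\kappa^2\tau$ switches, and its single moves have gain above $\Gamma$. The lift of every prefix lies in $\kappa\conv\hat V$, and so in $W(V)$ by completeness.

Since $U$ is not sparse, two of the $I$ prefixes that end at a cut differ by an element of $\kappa^2\tau\hat U$. This element is a combination of $\hat S$ with integer coefficients of absolute value at most $\kappa^2\tau$. Take the items between the two cuts, and cancel their lift by using alternative subsets in the switches. We obtain a packing with lift zero, loss at most $\Gamma$, and gain above $\Gamma$. Its $c'$-cost equals its $c_p'$-cost and is negative. This contradicts~\eqref{eq:opt} and proves the claim.

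\emph{Choosing the price.}
Consider the values $\Gamma=2^j/(2\nu)$ for $j\ge0$. One of three cases occurs.
\begin{enumerate}
\item[(i)] No sparse set is $(1/\nu)$-good. We take $\Gamma=1/(2\nu)$ and let $U_0$ be the set of all types.
\item[(ii)] For some $\Gamma$ there is a sparse $\Gamma$-good set $U_0$, but no sparse $2\Gamma$-good set.
\item[(iii)] For some $\Gamma\ge-c^*$ there is a sparse $\Gamma$-good set $U_0$.
\end{enumerate}
In each case $U_0$ is $\Gamma$-good. Mixing with $\mu^*$ shows that a mixture of cost $c^*+a\Gamma$ has $\mu(\neg U_0)\le(1+a)M_1$. Obtain $c''$ from $c'$ by subtracting $\Gamma/M_1$ for each move with type outside $U_0$. Then all mixtures have $c''$-cost at least $c^*-\Gamma$. By linear programming duality there is a price $p$ with
\[
c_p'(P)\ge c_p''(P)\ge c^*-\Gamma\qquad\text{for all packings }P .
\]
The expected gain under $\mu^*$ is at most $M_1\Gamma$. In cases (i) and (ii) this is the claim, and in case (iii) every packing has gain at most $\Gamma-c^*\le2\Gamma$. Hence some packing $P^*$ satisfies $c_p'(P^*)+\mathrm{gain}(P^*)\le c^*+M_1\Gamma$, and its gain is at most $(M_1+1)\Gamma$. Let $P_0$ consist of its moves with $c_p'(w)<-\Gamma$. Then $|P_0|\le M_1+1$ and $c_p''(P_0)\le c^*+M_1\Gamma$. Consequently, every packing $P$ that avoids the variables of $P_0$ has
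\[
c_p''(P)\ge-(M_1+1)\Gamma=:-m\gamma .
\]
Among such packings, let $P_1$ be a maximal one consisting of moves with $c_p''(w)<-\gamma$. Then $|P_1|\le m$. Let $E$ be the set of variables of $P_0\cup P_1$. Properties (a) and (b) follow because $c_p\ge c_p''$.

Since $m\ge\tau^{20}\ge6\kappa M_1^2$, we have $\Gamma/M_1\ge3\kappa\gamma$. In cases (ii) and (iii) put $U=U_0$. In case (i) put $U=\emptyset$, and note that $c_p\ge c_p''+1/(2\nu)=c_p''+\Gamma$. In all cases, a move that avoids $E$ and has its type outside $U$ satisfies $c_p(w)\ge2\kappa\gamma$.

For fixed $E$ and $U$, these inequalities, together with (a), (b) and $\gamma>0$, form a linear system in the $D+1$ unknowns $(p,\gamma)$. Its coefficients have $Q^{O(r)}$ bits, so it has a solution with $Q^{O(r)}$ bits. Rounding $\gamma$ up to a power of two preserves (a) and (b) and yields~(c).
\end{proof}

\end{document}
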